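\documentclass[11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\CC}{\mathcal{C}}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\title[Non-rigidity of Diophantine translations]{Non-smooth conjugacies and wandering domains for smooth diffeomorphisms with Diophantine rotation vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\geq2$ and every Diophantine $\alpha\in\R^d$, we construct a volume-preserving $\CC^\infty$ diffeomorphism of $\T^d$ which is topologically conjugate to the translation by $\alpha$, but not by a $\CC^1$ diffeomorphism, nor even by a bi-H\"older map. This disproves Krikorian's global rigidity conjecture in the smooth category. The same construction gives $\CC^\infty$ pseudo-rotations of the disc, with any Diophantine rotation number, which are not conjugate to a rotation. This answers a question of Herman. A variant gives $\CC^\infty$ diffeomorphisms of $\T^2$ which are semi-conjugate to any given Diophantine translation and have a wandering disc. The method is approximation by conjugation, with the distortion of the previous conjugacy taking the place of the Liouville condition.
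\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Linearization and geometric rigidity}
A smooth circle diffeomorphism without periodic points is topologically conjugate to a rotation, by Denjoy's theorem. The conjugacy is smooth when the rotation number is Diophantine, by the theorem of Herman and Yoccoz \cite{He1,Yo}. One can try to extend these two theorems by raising the genus or by raising the dimension.

In higher genus the objects are generalized interval exchange transformations. Denjoy's theorem fails for them \cite{MMY2}, but much of Herman's theory survives. The local theory is due to Marmi, Moussa and Yoccoz \cite{MMY3}; see also \cite{GGY}. Ghazouani and Ulcigrai proved that in genus two, for almost every linear model and under a necessary boundary condition, a topological conjugacy is $\CC^1$ \cite{GU1}, and in fact $\CC^{1+\beta}$ \cite{GU2}. They present these results \cite[\S1.1]{GU1} as instances of a general expectation: in zero entropy, a Diophantine condition should force topological conjugacies to be differentiable. The basic test of this expectation is the other extension, to tori and discs. We show that there both classical theorems fail, for $\CC^\infty$ maps and for every Diophantine frequency.

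\subsection{Failure of rigidity on tori}
Let $R_\alpha$ be the translation by $\alpha$ on $\T^d=\R^d/\Z^d$. The vector $\alpha\in\R^d$ is \emph{Diophantine} if there are $\gamma,\tau>0$ with $\operatorname{dist}(k\cdot\alpha,\Z)\geq\gamma|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. Krikorian conjectured that a $\CC^\infty$ diffeomorphism which is topologically conjugate to a Diophantine translation is smoothly conjugate to it. Khanin extended the conjecture to all minimal diffeomorphisms satisfying a Diophantine-type condition. Both conjectures are stated in \cite{Kh} and \cite[\S1.1]{GU1}, and both are disproved by the following result.

\begin{thma}[no global rigidity on tori]
Let $d\geq2$ and let $\alpha\in\R^d$ be Diophantine. There are a volume-preserving $\CC^\infty$ diffeomorphism $f$ of $\T^d$ and a homeomorphism $H$ homotopic to the identity such that $f=HR_\alpha H^{-1}$, and the iterates $(f^j)_{j\in\Z}$ are not uniformly H\"older for any exponent. In particular, no conjugacy between $f$ and $R_\alpha$ is a $\CC^1$ diffeomorphism, or even bi-H\"older.
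\end{thma}

\noindent{\it Local rigidity.} By KAM theory the conjecture holds for maps close to $R_\alpha$ in a sufficiently high $\CC^r$ norm, see \cite{Ka}. So the closeness assumption in that theory cannot be removed.

\subsection{Diophantine pseudo-rotations}
A \emph{pseudo-rotation} is an area- and orientation-preserving diffeomorphism of the closed disc which fixes the centre and has no other periodic point. Every Liouville number is the rotation number of a weakly mixing $\CC^\infty$ pseudo-rotation \cite{AK,FS}. Herman asked \cite{He2} whether a $\CC^\infty$ pseudo-rotation with Diophantine rotation number must be conjugate to a rotation. This is true near the boundary, and for maps close to the rotation \cite{FK}. In general the answer is no, for smooth as well as for topological conjugacy.

\begin{thmb}[non-linearizable Diophantine pseudo-rotations]
Let $\alpha\in\R$ be Diophantine. There are two $\CC^\infty$ pseudo-rotations $f$ and $f'$, equal to the rotation of angle $2\pi\alpha$ near the centre and near the boundary, such that:
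\begin{itemize}
\item[(i)] $f$ is topologically conjugate to this rotation, but no conjugacy is bi-H\"older;
\item[(ii)] $f'$ is not topologically conjugate to any rotation.
\end{itemize}
\end{thmb}

\subsection{Wandering domains}
McSwiggen \cite{McS} built Denjoy counterexamples on $\T^2$ of class $\CC^{3-\epsilon}$. Norton and Sullivan \cite{NS} excluded $\CC^3$ examples under a conformality assumption, and asked whether smoothness alone forces a semi-conjugacy to a minimal translation to be a homeomorphism. Wang and Zhang \cite{WZ} showed that it does not, using a Liouville vector and no wandering domain. To our knowledge, no $\CC^3$ example with a wandering domain was known, for any rotation vector.

\begin{thmc}[$\CC^\infty$ Denjoy counterexamples]
Let $\alpha\in\R^2$ be Diophantine. There are a $\CC^\infty$ diffeomorphism $f$ of $\T^2$ and a continuous map $\pi$ homotopic to the identity such that $\pi f=R_\alpha\pi$, the fibre $\pi^{-1}(0)$ contains an open disc, and $\pi^{-1}(z)$ is a single point for every $z\notin\Z\alpha$. In particular the iterates of this disc are pairwise disjoint.
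\end{thmc}

\noindent{\it The analytic case.} Our constructions use compactly supported maps. They say nothing about the real-analytic versions of these three questions.

\subsection{On the proof strategy, tools and related results}
We use the approximation by conjugation method of Anosov and Katok \cite{AK}, which normally requires a Liouville frequency. In its place we use the distortion of the conjugacy built so far. Where this conjugacy contracts very strongly, a $\CC^\infty$-negligible perturbation of the map acts in the linearizing coordinates as a substantial shear. The main point is that such places \emph{reproduce}: commutators of these shears build, at a smaller scale, places where the next conjugacy contracts still more strongly.

Several ingredients have precedents. Exploiting tiny perturbations at strongly hyperbolic places over a Diophantine rotation is the idea behind the smooth cocycles of Young \cite{You} and of Wang and You \cite{WY}. Hall \cite{Ha} obtained a $\CC^\infty$ Denjoy counterexample on the circle by allowing flat critical points. Conjugating a diffeomorphism very close to the identity is a standard device in the study of distortion elements \cite{CF}, and the flat affine action of \S\ref{sec:models} comes from the M\"uller--Tsuboi flattening trick. Generating vector fields by brackets of shears is the basis of Anders\'en--Lempert theory \cite{AL}. Lemma~\ref{lem:word} is a classical fact from control theory.

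\section{Background material}

Distances on $\R^2$ and $\T^2$ are measured in the sup norm $|\cdot|$. We write $\exp X$ for the time-one map of a vector field $X$, and $[X,Y]=XY-YX$. Let $g$ be a compactly supported diffeomorphism of $\R^2$. The \emph{copy} of $g$ of size $u\leq1$ centred at $c$ is the map $z\mapsto c+u\,g((z-c)/u)$. Its $\CC^r$ distance to the identity is at most $u^{-r}$ times that of $g$.

\subsection{Diophantine translations}
From now on $R=R_\alpha$ acts on $\T^2$, in one of two cases:
\begin{itemize}
\item[(T)] $\alpha\in\R^2$ is Diophantine, and we put $\mathbf v=(1,1)$;
\item[(A)] $\alpha=(\alpha_1,0)$ with $\alpha_1$ Diophantine, and we put $\mathbf v=(1,0)$.
\end{itemize}
In both cases the points $j\alpha\in\T^2$ satisfy $|j\alpha|\geq\gamma|j|^{-\tau}$ for $j\neq0$.

\begin{lemma}\label{lem:dense}
There is $\sigma>0$ such that, for all small $\epsilon>0$ and all $t\in\R$, any $\lceil\epsilon^{-\sigma}\rceil$ consecutive integers include one with $|j\alpha-t\mathbf v|\leq\epsilon$.
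\end{lemma}
\begin{proof}
Work on the closure of $\Z\alpha$, which is $\T^2$ or $\T\times\{0\}$. Fix an integer $r>\tau+2$. Take $\varphi\geq0$ supported in the $\epsilon$-ball around $t\mathbf v$, with $\int\varphi\geq c\epsilon^2$ and $\|\varphi\|_{\CC^r}\leq C\epsilon^{-r}$. Fourier series give $\varphi-\int\varphi=u\circ R-u$ with $|u|\leq C'\epsilon^{-r}$. So every Birkhoff sum of $\varphi$ of length at least $\epsilon^{-r-3}$ is positive.
\end{proof}

\subsection{Words in flows}
\begin{lemma}\label{lem:word}
Let $\mathcal L$ be a homogeneous Lie polynomial of degree $m\geq2$ in $k$ variables, and let $p\geq m$. There are indices $i_1,\dots,i_W$ and times $t_1,\dots,t_W$, with $\sum_{l:\,i_l=i}t_l=0$ for each $i$, such that the following holds. If $X_1,\dots,X_k$ and $X=\mathcal L(X_1,\dots,X_k)$ are complete smooth vector fields on $\R^2$, then as $\delta\to0$
$$
\exp(\delta t_WX_{i_W})\circ\cdots\circ\exp(\delta t_1X_{i_1})=\exp(\delta^mX)+O(\delta^p)
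$$
in the $\CC^p$ norm on every compact set.
\end{lemma}
\begin{proof}
A connected Lie group is generated by the one-parameter subgroups of any set of generators of its Lie algebra. Apply this to the free nilpotent group of step $p$ on $x_1,\dots,x_k$. We get an identity $e^{\mathcal L}=e^{t_1x_{i_1}}\cdots e^{t_Wx_{i_W}}$ of non-commutative series, modulo terms of degree larger than $p$. Its terms of degree one give the condition on the times. Now substitute the derivation $\delta X_i$ for $x_i$. This shows that the two maps in the statement, acting on functions by composition, have the same Taylor expansion in $\delta$ up to order $p$. Both are smooth in $(\delta,z)$, and the estimate follows.
\end{proof}

\subsection{Growth of derivatives}\label{sec:growth}
Fix a smooth odd function $h$ with $h(x)=x$ for $|x|\leq\frac12$, with $h>0$ on $(0,1)$ and $h=0$ on $[1,\infty)$, and with a single critical point in $(0,1)$. Put
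$$
X_1=h(x)\partial_y,\qquad X_2=h(y)\partial_x,\qquad
\Omega=[X_1,X_2]=h(x)h'(y)\partial_x-h'(x)h(y)\partial_y .
$$
The flow $A^t=\exp(t\Omega)$ preserves area and is supported in $[-1,1]^2$. On $[-\frac12,\frac12]^2$ we have $\Omega=x\partial_x-y\partial_y$. Exchanging $x$ and $y$ turns $A^t$ into $A^{-t}$.

\begin{lemma}\label{lem:growth}
Let $\eta>0$.
\begin{itemize}
\item[(a)] Let $Z$ be a compactly supported smooth vector field on $\R$ with $Z'\leq0$ at all its zeros. Then $D\exp(tZ)\leq C_\eta e^{\eta t}$ for $t\geq0$.
\item[(b)] $\|D^kA^t\|\leq C_\eta e^{k(1+\eta)|t|}$ for $k=1,2$ and $t\in\R$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The set $\{Z'\geq\eta\}$ is compact and contains no zero of $Z$. Orbits are monotone, so they spend a bounded time in it. Integrate $Z'$ along the orbit.

(b) For a smooth flow on a compact invariant set, $\lim_{t\to\infty}\frac1t\log\max\|DA^t\|$ is the supremum of the top Lyapunov exponents of the ergodic measures \cite{Sch}. In the plane an ergodic measure is carried by a periodic orbit or a fixed point. A periodic orbit of an area-preserving planar flow has zero exponents. At a fixed point, the square of an eigenvalue of $D\Omega$ is
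$$h'(x)^2h'(y)^2-h(x)h''(x)h(y)h''(y).$$
This is $0$ or $1$ if $h(x)h(y)=0$. Otherwise $x$ and $y$ both maximize $|h|$, and it is non-positive. This proves the case $k=1$, negative times following by symmetry. The case $k=2$ follows from $\|D^2A^t\|\leq C\int_0^t\|DA^{t-u}\|\,\|DA^u\|^2du$.
\end{proof}

\section{The conjugation scheme}

\subsection{Outline of the proof}
Our maps are limits of
$$
f_n=H_nRH_n^{-1},\qquad H_n=K_{n_0}\circ\cdots\circ K_n .
$$
The diffeomorphism $K_n$ is supported in a Rohlin tower over a small square. As one climbs the tower, $K_n$ changes by a sequence of \emph{steps}. The map $f_n$ differs from $f_{n-1}$ by these steps, conjugated by $H_{n-1}$.

Most steps are shears which are large in $\CC^r$. We execute them on floors where $H_{n-1}$ contracts them so strongly that they become negligible. By Lemma~\ref{lem:word}, a word in these shears equals a short piece of a model flow, up to a remainder small enough to be corrected directly. Repeating the word, we run the model flow for a long time. This creates the contracting floors needed by the next tower.

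\smallskip\noindent{\it Organization of the proof.} This section sets up the towers and proves a convergence criterion. In \S\ref{sec:cons} the model flow is $A^t$, and we prove Theorems A and B. In \S\ref{sec:diss} we use dissipative model flows and prove Theorem C.

\subsection{Choice of the scales}
We shall use finitely many model vector fields, fixed once and for all in \S\ref{sec:growth} and \S\ref{sec:models}. For an integer $s\geq2$, we apply to them Lemma~\ref{lem:word} with $p=s^4$ and Lemma~\ref{lem:growth} with $\eta=s^{-6}$. This produces finitely many constants which depend only on $s$: lengths and times of words, $\CC^p$ bounds on their factors and remainders, inverses of smallness thresholds for $\delta$, and $C_\eta$. Let $\mathsf C(s)$ bound all of them.

Choose integers $s_n\to\infty$, with $s_1=2$ and $s_n\leq s_{n+1}\leq s_n+1$, so slowly that $\mathsf C(s_n)\leq n$ for large $n$. At generation $n$ we always take $p=s_n^4$ and $\eta=s_n^{-6}$. Define
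$$
\ell_1=\tfrac12,\qquad \ell_{n+1}=\ell_n^{s_n},\qquad \delta_n=\ell_{n-2},\qquad N_n=\delta_n^{-4},\qquad w_n=\frac{\ell_n}{200N_{n+1}} .
$$
For large $n$ we have $\ell_n^2\leq w_n\leq\ell_n$ and $\ell_{n+1}\geq\delta_n^{s_n^3}$.

We write $u\lesssim v$ if $u\leq\delta_n^{-o(1)}v$ as $n\to\infty$, uniformly in all other parameters. The sequence $\log(1/\delta_n)$ grows faster than any geometric sequence, and $\log(1/\ell_{n+3})\leq(s_n+2)^5\log(1/\delta_n)$. Hence
\begin{equation}\label{eq:neg}
\mathsf C(s_n)\lesssim1,\qquad \log(1/\ell_{n+3})\lesssim1,\qquad \ell_{n+3}^{-\eta}\lesssim1,\qquad \prod_{j<n}\delta_j^{-1}\lesssim1 .
\end{equation}
The first generation $n_0$ is taken so large that the finitely many asymptotic inequalities used below, other than those depending on a differentiability order $r$, hold for all $n\geq n_0$.

\subsection{Towers and passages}
Let $Q_n=[-\ell_n,\ell_n]^2$. For each $n\geq n_0$ we choose integers $j_n(i)$, $|i|\leq N_n$, increasing in $i$ and with $j_n(0)=0$. For $n=n_0$ we take $j_n(i)=i$. For $n>n_0$, Lemma~\ref{lem:dense} lets us choose them with gaps at most $\lceil w_{n-1}^{-\sigma}\rceil$ and with
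\begin{equation}\label{eq:plan}
|j_n(i)\alpha-20\,i\,w_{n-1}\mathbf v|\leq w_{n-1}.
\end{equation}
For $n>n_0$ put
$$\Lambda_n=\{j_n(i)\alpha:|i|\leq N_n\}\subset\tfrac18Q_{n-1}.$$
This set contains $0$. Two values of the same coordinate on $\Lambda_n$ are either equal or at least $18w_{n-1}$ apart.

Put $a_{n_0-1}=b_{n_0-1}=0$, and then $a_n=j_n(-N_n)+a_{n-1}$ and $b_n=j_n(N_n)+b_{n-1}$. By induction $b_n-a_n\leq\ell_{n-1}^{-2\sigma-2}$. Since $s_n\to\infty$, the Diophantine condition gives
\begin{equation}\label{eq:sep}
|j\alpha|>\sqrt{\ell_n}\qquad\text{for }0<|j|\leq b_n-a_n+1 .
\end{equation}
So the \emph{floors} $Q_n+j\alpha$, $a_n\leq j\leq b_n$, are disjoint. They form the \emph{tower} of generation $n$.

The \emph{$i$-th passage} is the time interval $j_n(i)+[a_{n-1},b_{n-1}]$. By \eqref{eq:sep} at generation $n-1$, the passages are disjoint. During the $i$-th passage the tower $n$ runs through the tower $n-1$. More precisely, its floor $j_n(i)+j$ lies in the floor $j$ of the tower $n-1$, at the position $j_n(i)\alpha+Q_n\subset Q_{n-1}$.

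\subsection{Programs and convergence}
A \emph{program} of generation $n$ is a list of smooth diffeomorphisms $g_i$, $|i|\leq N_n$, supported in $Q_n$ and called \emph{steps}, such that
$$
g_{-N_n}=g_0=\id,\qquad g_{N_n}\circ\cdots\circ g_{-N_n}=\id .
$$
The step $g_i$ is \emph{executed} at a chosen time of the $i$-th passage. A step equal to the identity is a \emph{pause}. The \emph{state} $k_j$ is the composition of the steps executed up to time $j$. Define $K_n$ by
$$K_n(z+j\alpha)=k_j(z)+j\alpha\qquad(z\in Q_n,\ a_n\leq j\leq b_n),$$
and by the identity outside the tower. Define $H_n$ and $f_n$ as in the outline, with $H_{n_0-1}=\id$.

\begin{lemma}\label{lem:clean}
On the first floor of each passage of generation $n$ we have $H_{n-1}=\id$. On the floor $a_n$ we have $H_n=\id$.
\end{lemma}
\begin{proof}
The first claim implies the second, because $a_n$ begins a passage and $k_{a_n}=\id$. The second claim for $n-1$ implies the first for $n$, because the floors in question lie in the floor $a_{n-1}$ of the tower $n-1$.
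\end{proof}

An \emph{amplifier} of generation $n$ is the state $k_m$ at the first time $m$ of a passage whose step is a pause. By Lemma~\ref{lem:clean}, on the floor $m$ the whole conjugacy $H_n$ is given by $k_m$. The steps $g_i$ of generation $n+1$ will be of two kinds.
\begin{itemize}
\item A \emph{direct} step is executed at the first time of its passage. Its \emph{effect} is $g_i$ itself.
\item A step \emph{amplified by} $k_m$ is executed at the time $j_{n+1}(i)+m$. Its \emph{effect} is $k_m\,T g_iT^{-1}k_m^{-1}$, where $T$ is the translation by $j_{n+1}(i)\alpha\in\Lambda_{n+1}$.
\end{itemize}
At generation $n_0$ each passage has a single time, at which the step is executed. No smallness is required of this generation.

\begin{proposition}[convergence]\label{prop:conv}
Suppose that for every $r$ and all large $n$, the effects of the steps of generation $n$ are within $2^{-n}$ of the identity in $\CC^r$. Then $f_n$ converges in $\CC^\infty$ to a diffeomorphism $f$, and $H_n^{-1}$ converges uniformly to a map $\pi$ homotopic to the identity. Moreover $\pi f=R\pi$ and
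\begin{equation}\label{eq:pi}
|\pi-H_n^{-1}|\leq3\ell_{n+1}.
\end{equation}
\end{proposition}
\begin{proof}
The map $S_n=K_nRK_n^{-1}R^{-1}$ acts as $k_jk_{j-1}^{-1}$ on the floor $j$. So it equals each step on the floor where that step is executed, and it is the identity elsewhere. We have
$$f_n=\Sigma_n\circ f_{n-1},\qquad \Sigma_n=H_{n-1}S_nH_{n-1}^{-1}.$$
By Lemma~\ref{lem:clean}, $\Sigma_n$ is a product of translates of the effects, with disjoint supports. Hence $\sum_n\|\Sigma_n-\id\|_{\CC^r}<\infty$ for every $r$. By the chain rule and induction on $r$, the $f_n$ are bounded and Cauchy in every $\CC^r$. Their Jacobians are bounded below, so the limit is a diffeomorphism.

Next, $H_n^{-1}=K_n^{-1}H_{n-1}^{-1}$, and $K_n$ moves points by at most $2\ell_n$. This gives the convergence to $\pi$ and \eqref{eq:pi}. Finally, pass to the limit in $H_n^{-1}f_n=RH_n^{-1}$.
\end{proof}

\section{The area-preserving construction}\label{sec:cons}

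In this section we are in case (T) or (A). We fix $n\geq n_0$, write $\delta=\delta_n$, and put
$$
L_n=\lfloor\log(w_n^2/\ell_{n+1})\rfloor,\qquad\text{so that}\qquad e^{-L_n}\leq e\,\ell_n^{s_n-4}.
$$

\subsection{Amplified shears}
The \emph{cells} of generation $n$ are the disjoint squares $c+[-w_n,w_n]^2\subset Q_n$, for $c\in\Lambda_{n+1}$. Let $G_n\subset\frac18Q_{n+1}$ be the product of the two coordinate projections of $\Lambda_{n+2}$. For a diffeomorphism $g$ supported in $[-2,2]^2$, let $g^{[n]}$ be the map made of the copies of $g$ of size $w_{n+1}$ centred at the points of $\Lambda_{n+1}+G_n$. These copies have disjoint supports.

The two amplifiers of generation $n$ will be $(A^{\pm L_{n+1}})^{[n]}$. Note that $\Lambda_{n+2}\subset G_n$. So, whatever the passage, these amplifiers act on each cell of generation $n+1$ as the copy of $A^{\pm L_{n+1}}$ supported in that cell.

Use coordinates in which a given cell of generation $n$ is $[-1,1]^2$. Then $G_n$ becomes a product set $\{x_a\}\times\{y_b\}$, and the copies have size $\varepsilon=w_{n+1}/w_n$. They all lie in the central square of half-side $\ell_{n+1}/w_n\leq w_ne^{-L_n}$.

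\begin{lemma}\label{lem:shear}
There are divergence-free fields $\tilde X_1,\tilde X_2$, supported in $[-1,1]^2$, such that:
\begin{itemize}
\item[(a)] on $[-\frac12,\frac12]^2$ we have $\tilde X_1=\sum_a\varepsilon h(\frac{x-x_a}{\varepsilon})\partial_y$ and $\tilde X_2=\sum_b\varepsilon h(\frac{y-y_b}{\varepsilon})\partial_x$;
\item[(b)] $\tilde X_1=0$ for $|x|>\frac1{10}$, and $\tilde X_2=0$ for $|y|>\frac1{10}$;
\item[(c)] $|\tilde X_i|\lesssim\varepsilon$ and $\|D\tilde X_i\|\lesssim1$;
\item[(d)] $(A^{L_n})_*\tilde X_1$ and $(A^{-L_n})_*\tilde X_2$ have $\CC^r$ norm at most $C_re^{-2L_n}\ell_n^{-7(r+1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
By the symmetry between $x$ and $y$, it is enough to construct $\tilde X_1$. Write $L=L_n$. As $h$ is odd, it has a primitive $\hat h$ supported in $[-1,1]$. Fix a function $\theta$ supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. Put
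$$
\Phi(x)=\sum_a\varepsilon^2\hat h\Big(\frac{x-x_a}{\varepsilon}\Big),\qquad F(x,y)=\Phi(e^{-L}x)\,\theta(y),\qquad \tilde F=F\circ A^L .
$$
Let $\tilde X_1=\partial_x\tilde F\,\partial_y-\partial_y\tilde F\,\partial_x$ be the Hamiltonian field of $\tilde F$.

Put $\nu=e^{-L}/\varepsilon$. The definitions give $1\leq\nu\leq200eN_{n+2}/w_n\leq\ell_n^{-7}$. The derivatives of order $k$ of $F$ are at most $C_k\varepsilon^2\nu^k$, and $\varepsilon\leq e^{-L}$. Since $A^L$ preserves area, $(A^L)_*\tilde X_1$ is the Hamiltonian field of $F$. This gives (d).

By Lemma~\ref{lem:growth}(b) and \eqref{eq:neg}, $\|D^kA^L\|\lesssim e^{kL}$ for $k=1,2$. Hence
$$
|D\tilde F|\lesssim\varepsilon^2\nu e^L=\varepsilon,\qquad |D^2\tilde F|\lesssim\varepsilon^2(\nu^2+\nu)e^{2L}\leq2,
$$
which is (c).

On the strip $|x|\leq\frac12$ we have $\Omega=xh'(y)\partial_x-h(y)\partial_y$. Let $\varphi^t$ be the flow of $-h$ on $\R$. As long as a backward orbit stays in the strip, it is given by
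$$
A^{-t}(x,y)=\big(x\,D\varphi^t(\varphi^{-t}y),\ \varphi^{-t}y\big).
$$
On the support of $F$ we have $|x|\leq w_n\leq\delta$. By Lemma~\ref{lem:growth}(a), $D\varphi^t\lesssim1$ for $0\leq t\leq L$. So up to time $L$ the backward orbits of this support stay in $|x|\leq\frac1{10}$. This proves (b).

Along these backward orbits $|y|$ is non-decreasing. So if such an orbit ends in $[-\frac12,\frac12]^2$, it lies entirely in this square, where the flow is linear. It then ends at a point with $|x|\leq w_ne^{-L}$. Hence, on $[-\frac12,\frac12]^2$, both $\tilde F$ and $\Phi$ vanish for $|x|>w_ne^{-L}$. For $|x|\leq w_ne^{-L}$ we have $\tilde F(x,y)=F(e^Lx,e^{-L}y)=\Phi(x)$. This proves (a).
\end{proof}

\subsection{The program}
Let $\mathbf w$ be the word given by Lemma~\ref{lem:word} for $\Omega=[X_1,X_2]$. Its factors move points by less than $1$ in total. So if $|x|\geq2$ or $|y|\geq2$, one of the two fields vanishes along the trajectory of $(x,y)$, and the other acts for total time zero. Therefore
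$$\mathbf e=A^{\delta^2}\circ\mathbf w^{-1}$$
is supported in $[-2,2]^2$. It preserves area, and $\|\mathbf e^{\pm1}-\id\|_{\CC^p}\lesssim\delta^p$.

A \emph{block} is the following list of $W+1\lesssim1$ steps. First come the maps $\exp(\delta t_l\tilde X_{i_l})$, $1\leq l\leq W$, each performed in all cells at once. Such a step is amplified by $(A^{L_n})^{[n-1]}$ if $i_l=1$, and by $(A^{-L_n})^{[n-1]}$ if $i_l=2$. The last step is the direct step $\mathbf e^{[n]}$. An \emph{inverse block} consists of the inverse steps in the reverse order.

\begin{lemma}\label{lem:block}
The product of a block is $(A^{\delta^2})^{[n]}$. The product of its first $l\leq W$ steps is $2$-Lipschitz and moves points by at most $w_{n+1}$. For every $r$ and all large $n$, the effects of its steps and of their inverses are within $2^{-n}$ of the identity in $\CC^r$.
\end{lemma}
\begin{proof}
The second claim follows from Lemma~\ref{lem:shear}(c), since $\delta\sum|t_l|\lesssim\delta$. In the coordinates of a cell, trajectories thus move by less than $\varepsilon$.

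Consider a point within $2\varepsilon$ of some $(x_a,y_b)$. By (a), along its trajectory the fields $\tilde X_i$ are rescaled translates of the $X_i$. For any other point, (a) and (b) show that one of the two fields vanishes along the trajectory, so the point is fixed by the word. Hence the first $W$ steps have product $\mathbf w^{[n]}$, which proves the first claim.

The effect of an amplified step consists of copies of size $w_n$ of the flow, for a time at most $1$, of a field in (d). Its $\CC^r$ distance to the identity is at most
$$C_rw_n^{-r}e^{-2L_n}\ell_n^{-7(r+1)}\leq C_r'\,\ell_n^{2s_n-9r-15}.$$
For the direct step and $r\leq p$, the distance is $\lesssim\delta^pw_{n+1}^{-r}\leq\delta^{s_n^4-2rs_n^3}$. Both bounds are below $2^{-n}$ for large $n$.
\end{proof}

The program of generation $n$ uses the passages $i>0$, as follows:
\begin{enumerate}
\item run $L_{n+1}\delta^{-2}$ blocks, and pause;
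\item run $2L_{n+1}\delta^{-2}$ inverse blocks, and pause;
\item run $L_{n+1}\delta^{-2}$ blocks.
\end{enumerate}
This takes $\lesssim\delta^{-2}$ steps, fewer than $N_n$. All remaining steps are pauses. The pauses in (1) and (2) provide the amplifiers $(A^{\pm L_{n+1}})^{[n]}$ needed by generation $n+1$. So Proposition~\ref{prop:conv} applies, and the limit $f$ preserves area.

\subsection{The conjugacy}
\begin{proposition}\label{prop:conj}
The maps $H_n$ converge uniformly to a homeomorphism $H$, and $f=HRH^{-1}$. The iterates of $f$ are not uniformly H\"older for any exponent.
\end{proposition}
\begin{proof}
Every state has the form $u\circ(A^t)^{[n]}$, with $|t|\leq L_{n+1}$ and $u$ a partial product as in Lemma~\ref{lem:block}. So $K_n$ moves points by at most $3w_{n+1}\leq\ell_{n+1}$. By Lemma~\ref{lem:growth}(b) and \eqref{eq:neg}, $\Lip K_n\lesssim e^{L_{n+1}}\leq\ell_{n+1}^2/\ell_{n+2}$, and therefore
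$$\Lip K_n\leq\frac{\ell_{n+1}}{2\ell_{n+2}} .$$
The product of these bounds telescopes, and
$$|H_n-H_{n-1}|\leq\ell_{n+1}\Lip H_{n-1}\leq2^{n_0-n}.$$
Thus $H_n$ and $H_n^{-1}$ both converge uniformly, and their limits $H$ and $\pi$ are inverse to each other.

Let $m$ be the time of the amplifier $(A^{L_{n+1}})^{[n]}$. Consider two floors of the first passage of generation $n+1$: the floor $F'$ at time $a_{n+1}$, and the floor $F$ at time $j_{n+1}(-N_{n+1})+m$. Then $R^qF=F'$ with $q=a_n-m$. During this passage the state of generation $n+1$ is the identity. So $H_{n+1}=\id$ on $F'$, while near the centre $c$ of $F$ the map $H_{n+1}$ is the copy of $A^{L_{n+1}}$ of size $w_{n+1}$.

Put $z^\pm=c\pm(0,w_{n+1}/2)$ and $\xi^\pm=H_{n+1}(z^\pm)$. Then
$$|\xi^+-\xi^-|=e^{-L_{n+1}}w_{n+1}.$$
By \eqref{eq:pi}, $H^{-1}(\xi^\pm)$ is within $3\ell_{n+2}$ of $z^\pm$. So $R^qH^{-1}(\xi^\pm)$ lies in the middle half of $F'$. There $H$ moves points by at most $3\ell_{n+2}$, since $H=\lim_k H_{n+1}K_{n+2}\cdots K_k$. Hence
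$$|f^q(\xi^+)-f^q(\xi^-)|\geq w_{n+1}-12\ell_{n+2}\geq w_{n+1}/2 .$$
As $e^{-L_{n+1}}$ is eventually smaller than any fixed power of $w_{n+1}$, no uniform H\"older bound can hold.
\end{proof}

\begin{proposition}\label{prop:prox}
There is also an area-preserving $\CC^\infty$ limit $f'$ of the scheme for which two distinct points $\xi,\xi'$ satisfy $\inf_j|f'^j(\xi)-f'^j(\xi')|=0$.
\end{proposition}
\begin{proof}
Put $t_n=\lceil\log(w_{n+1}/w_{n+2})\rceil\lesssim1$. Modify the program by running $t_n\delta^{-2}$ blocks in the passages $-N_n<i<0$, and as many inverse blocks just after the passage $0$. Proposition~\ref{prop:conv} still applies and gives $f'$ and $\pi$.

Now the state at time $0$ is $(A^{t_n})^{[n]}$. Let $I_n=[-w_n/2,w_n/2]\times\{0\}$. As $A^t$ expands the $x$-axis by $e^t$ near $0$, we have $K_n(I_{n+2})\supset I_{n+1}$. So $H_n^{-1}(I_{n_0+1})\subset I_{n+2}$, and $\pi(I_{n_0+1})=\{0\}$. Then $f'^{\,a_n}(I_{n_0+1})\subset\pi^{-1}(a_n\alpha)$. By \eqref{eq:pi} and Lemma~\ref{lem:clean}, this fibre has diameter at most $6\ell_{n+1}$. Take for $\xi,\xi'$ the endpoints of $I_{n_0+1}$.
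\end{proof}

\subsection{Deduction of Theorems A and B}
\begin{proof}[Proof of Theorem A]
For $d=2$ this is Proposition~\ref{prop:conj} in case (T). For $d>2$, the vector $(\alpha_1,\alpha_2)$ is Diophantine, and we take the product of its example with $R_{(\alpha_3,\dots,\alpha_d)}$. A bi-H\"older conjugacy with an isometry would make the iterates uniformly H\"older.
\end{proof}

\begin{proof}[Proof of Theorem B]
Use case (A). All the $K_n$ are supported in the band $|y|\leq\ell_{n_0}$. Outside this band, $f=f'=R$ and $H=\id$. The map $(x,y)\mapsto\sqrt{y+1/2}\;e^{2\pi ix}$ identifies $\{|y|<\frac14\}$ with an annulus in the disc, and multiplies area by a constant. Transport $f$ and $f'$ to this annulus and extend them by the rotation. They have no periodic point in the annulus, since they are semi-conjugate to $R$. So they are pseudo-rotations.

Part (i) is Proposition~\ref{prop:conj}. Part (ii) follows from Proposition~\ref{prop:prox}: under a map conjugate to a rotation, any two distinct orbits stay a positive distance apart.
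\end{proof}

\section{Wandering domains}\label{sec:diss}

We are now in case (T), with the same towers but new programs. We fix $n\geq n_0$ and put
$$
\delta=\delta_n,\qquad \lambda=\ell_n/\ell_{n+1},\qquad L_n=\lceil\log(1/\ell_{n+2})\rceil .
$$
Note that $\lambda$ is a power of $2$ and $\delta\lambda\geq1$. Unless stated otherwise, we use coordinates in which $Q_n=[-1,1]^2$.

\subsection{Model fields and amplified steps}\label{sec:models}
Fix increasing diffeomorphisms $\Phi_0,\Phi_1:(-1,1)\to\R$ such that
$$\Phi_0(y)=y,\quad \Phi_1(y)=\log(1+y)\quad\text{for }|y|\leq\tfrac12,\qquad |\Phi_i(y)|=\exp\exp\tfrac1{1-|y|}\quad\text{near }\pm1.$$
Put $Y_i=1/\Phi_i'$ and $Z_i=-\Phi_i/\Phi_i'$. These functions are flat at $\pm1$, and we extend them by zero. On $[-\frac12,\frac12]$ we have $Y_0=1$ and $Y_1=1+y$. Lemma~\ref{lem:growth}(a) applies to $Z_i$.

Fix $\chi:\R\to[0,1]$ supported in $[-3,3]$ and equal to $1$ on $[-2,2]$. Fix $\zeta$ supported in $[-2,2]$, with $\zeta(x)=x\log2$ on $[-1,1]$ and $\zeta'\leq\log 2$. The model fields are
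\begin{gather*}
\Omega_0=\chi(x)Z_0(y)\partial_y,\qquad \Omega_1=\chi(x)Z_1(y)\partial_y,\qquad \Omega_2=Z_0(x)\chi(y)\partial_x,\\
\Omega_3=\zeta(x)\chi(y)\partial_x,\qquad \Omega_4=\chi(x)\zeta(y)\partial_y .
\end{gather*}
For $\beta$ supported in $[-1,1]$, the amplified steps will be
$$
V_i(\beta)=\exp\big(\beta(x)Y_i(y)\partial_y\big)\quad(i=0,1),\qquad V_2(\beta)=\exp\big(\beta(y)Y_0(x)\partial_x\big).
$$
In the coordinate $\Phi_i$, the flow of $Y_i$ is a translation and the flow of $Z_i$ is multiplication by $e^{-t}$. Hence
\begin{equation}\label{eq:aff}
\exp(L\Omega_i)\circ V_i(\beta)\circ\exp(-L\Omega_i)=V_i(e^{-L}\beta)\qquad(i=0,1,2).
\end{equation}

\subsection{Running the model flows}
Call a field \emph{vertical} if it is $\phi(x)\partial_y$ or $\phi(x)y\partial_y$, with $\phi$ supported in $[-4,4]$. Call it \emph{horizontal} if it is $\psi(y)\partial_x$, with $\psi$ supported in $[-3,3]$.

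\begin{lemma}\label{lem:brackets}
Each $\Omega_k$ is a homogeneous Lie polynomial, of degree $m\in\{2,3\}$, in vertical and horizontal fields. Every monomial contains a horizontal field.
\end{lemma}
\begin{proof}
Let $F=F(x)$ and $G=G(y)$ be supported in $[-3,3]$. Choose $\phi=\phi(x)$ supported in $[-4,4]$ with $\phi'=1$ on $[-3,3]$. Direct computation gives
\begin{align*}
FG\,\partial_x&=[F\partial_y,\;yG\,\partial_x]-[Fy\,\partial_y,\;G\,\partial_x],\\
\phi'G\,\partial_y&=[\phi\,\partial_y,\;(yG'-G)\partial_x]-[\phi y\,\partial_y,\;G'\partial_x],\\
2FG\,\partial_y&=[F\partial_y,\;\phi'yG\,\partial_y]-[Fy\,\partial_y,\;\phi'G\,\partial_y].
\end{align*}
The first identity treats $\Omega_2$ and $\Omega_3$. For the other three fields, insert the second identity, for $G$ and for $yG$, into the third.
\end{proof}

\begin{lemma}\label{lem:synth}
Let $128\leq\mu\leq64\lambda$, and let $\{x_a\}\subset[-\frac18,\frac18]$ be a $20/\mu$-separated set. Let $0\leq k\leq4$, with $m$ as above. Consider the map made of the copies of $\exp(\delta^m\Omega_k)$ of size $1/\mu$ centred at the points $(x_a,0)$. It is a product of $\lesssim1$ steps, such that:
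\begin{itemize}
\item[(a)] all steps but the last have the form $V_i(\beta)$, with $\|\beta\|_{\CC^r}\lesssim\mu^r$ for $r\leq p$;
\item[(b)] the last step is made of copies of size $1/\mu$ of a map $\mathbf e$ with $\|\mathbf e^{\pm1}-\id\|_{\CC^p}\lesssim\delta^p$;
\item[(c)] every partial product has derivative $\lesssim1+\delta\mu$.
\end{itemize}
\end{lemma}
\begin{proof}
Take the word given by Lemmas~\ref{lem:brackets} and \ref{lem:word}. Let $B_1,\dots,B_M$ be its horizontal factors, in order of application. Let $v_l$ be the product of the vertical factors standing to the left of $B_l$, and let $v$ be the product of all the vertical factors. The word equals $\mathbf w\circ v$, where
$$
\mathbf w=(v_MB_Mv_M^{-1})\circ\cdots\circ(v_1B_1v_1^{-1}).
$$
Lemma~\ref{lem:word}, applied with the horizontal fields replaced by $0$, gives $v=\id+O(\delta^p)$ on compact sets.

Each conjugate $v_lB_lv_l^{-1}$ is supported in $|y|\leq4$. Where $|x|\geq5$, the $v_l$ act trivially, and the $B_l$ commute and cancel. So $\mathbf w$ is supported in $[-5,5]^2$. Hence $\mathbf e=\exp(\delta^m\Omega_k)\circ\mathbf w^{-1}$ is supported there too, and satisfies the bound in (b).

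We now transplant $\mathbf w$. Write $B_l=\exp(\psi_l(y)\partial_x)$ and $v_l(x,y)=(x,e^{\phi_1(x)}y+\phi_0(x))$. The functions $\psi_l,\phi_0,\phi_1$ have $\CC^p$ norm $\lesssim\delta$. Put
$$
\beta_1(x)=\sum_a\phi_1(\mu(x-x_a)),\qquad \beta_0(x)=1-e^{\beta_1(x)}+\frac1\mu\sum_a\phi_0(\mu(x-x_a)),
$$
$$
\tilde v_l=V_0(\beta_0)\circ V_1(\beta_1),\qquad \tilde B_l=V_2\big(\psi_l(\mu\,\cdot)/\mu\big).
$$
On the band $|y|\leq5/\mu$, the map $V_1(\beta_1)$ sends $y$ to $e^{\beta_1}(1+y)-1$, and $V_0(\beta_0)$ then adds $\beta_0$. So on this band $\tilde v_l$ is the rescaled $v_l$ near each $(x_a,0)$, and the identity elsewhere. Likewise $\tilde B_l$ is the rescaled $B_l$ on $|x|\leq\frac14$.

The conjugate $\tilde v_l\tilde B_l\tilde v_l^{-1}$ depends only on the restriction of $\tilde v_l$ to the support of $\tilde B_l$, which lies in the band. So the product of these conjugates is the copy of $\mathbf w$ near each $(x_a,0)$. It is the identity elsewhere, because the $\tilde B_l$ commute and cancel. Each conjugate is a product of five steps as in (a). Adding the copies of $\mathbf e$ gives the required map.

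For (c), note that the conjugates and the $\tilde B_l$ are within $\lesssim\delta$ of the identity in $\CC^1$. So any product of complete conjugates is $2$-Lipschitz. The incomplete conjugates are
$$
V_0(-\beta_0),\qquad \tilde v_l^{-1},\qquad \tilde B_l\tilde v_l^{-1},\qquad V_0(-\beta_0)\circ(\tilde v_l\tilde B_l\tilde v_l^{-1}).
$$
The maps $V_0(-\beta_0)$ and $\tilde v_l^{-1}$ preserve $x$. Their $y$-derivatives are bounded and their $x$-derivatives are $\lesssim\delta\mu$. This proves (c).
\end{proof}

Repeating these steps $t\delta^{-m}$ times, we can thus \emph{run} the flow of $\Omega_k$ at size $1/\mu$ for any integer time $t$. To \emph{undo} a list of steps is to execute their inverses in the reverse order, which goes back through the same states.

\subsection{The program}
Let $E=\exp\Omega_4\circ\exp\Omega_3$, and let $E_\mu$ be its copy of size $1/\mu$ centred at $0$. The map $E$ is supported in $[-3,3]^2$ and is multiplication by $2$ on $[-\frac12,\frac12]^2$. It preserves $[-2,2]^2$, and $\|DE\|\leq2$ there. So
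$$
\mathcal E=E_{128}\circ E_{256}\circ\cdots\circ E_{64\lambda}
$$
maps $\frac1{128}Q_{n+1}$ linearly onto $\frac1{128}Q_n$.

Let $(x_a,y_a)$ be the points of $\Lambda_{n+1}$. By \eqref{eq:plan} there is a function $g$ supported in $[-1,1]$, equal to $y_a$ on $|x-x_a|\leq1/\lambda$, with $|g|\leq\frac18$, $|g'|\leq C$ and $\|g\|_{\CC^r}\leq C_r\lambda^r$. The step $V_0(-g)$ has bounded derivative. It translates the square $(x_a,y_a)+Q_{n+1}$ onto $(x_a,0)+Q_{n+1}$.

The program of generation $n$ is as follows:
\begin{enumerate}
\item in the passages $-N_n<i<0$, build $\mathcal E$ by running $\Omega_3$ and then $\Omega_4$ for time $1$ at each of the sizes $\frac1{64\lambda},\frac1{32\lambda},\dots,\frac1{128}$, with the single centre $0$;
\item after the passage $0$, undo (1);
\item execute $V_0(-g)$;
\item for $k=0,1,2$ in turn, run $\Omega_k$ for time $L_{n+1}$ at size $1/\lambda$ with centres $(x_a,0)$, pause, and undo this run;
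\item execute $V_0(g)$.
\end{enumerate}
By \eqref{eq:neg} this takes $\lesssim\delta^{-3}$ steps, fewer than $N_n$. All remaining steps are pauses.

The three pauses in (4) are the amplifiers. On each square $c+Q_{n+1}$ with $c\in\Lambda_{n+1}$, the $k$-th amplifier is a translation followed by a copy of $\exp(L_{n+1}\Omega_k)$. We amplify each step $V_k(\beta)$ by the $k$-th amplifier of the previous generation. The steps made of copies of $\mathbf e^{\pm1}$ are direct.

By \eqref{eq:aff}, the effect of a step $V_k(\beta)$ of generation $n$ is, in the coordinates of $\T^2$, a copy of size $\ell_n$ of $V_k(e^{-L_n}\beta)$. For fixed $r$, its $\CC^r$ distance to the identity is $\lesssim\ell_{n+2}\ell_{n+1}^{-r}$. For a direct step this distance is $\lesssim\delta^p\ell_{n+1}^{-r}\leq\delta^{s_n^4-rs_n^3}$. So Proposition~\ref{prop:conv} applies and gives $f$ and $\pi$.

\subsection{The fibres of the semi-conjugacy}
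\begin{lemma}\label{lem:der}
Every state $k_j$ satisfies $\|Dk_j(z)\|\lesssim\delta\lambda+\min(\lambda,1/|z|)$.
\end{lemma}
\begin{proof}
Let $k\leq2$ and $0\leq t\leq L_{n+1}$. By Lemma~\ref{lem:growth}(a) and \eqref{eq:neg}, the map $\exp(t\Omega_k)$ has derivative $\lesssim1$; its off-diagonal entry is $O(t)$. With Lemma~\ref{lem:synth}(c), this shows that the states in parts (3)--(5) have derivative $\lesssim\delta\lambda$.

In parts (1) and (2) a state has the form $u\circ\kappa$. Here $\kappa$ is the part of $\mathcal E$ built so far, ending with a partial flow at some size $1/\mu$, and $\|Du\|\lesssim1+\delta\mu$. The factors $E_{\mu'}$ with $\mu'|z|>3$ act trivially near $z$. If $E_{\mu_1}$ is the first other factor, then $\mu_1\leq\min(64\lambda,3/|z|)$. After it, the point lies in $[-2/\mu',2/\mu']^2$ for each later factor $E_{\mu'}$, so each of these has derivative at most $2$. Thus $\|D\kappa(z)\|\leq C\max(1,\mu_1/\mu)$, and the lemma follows.
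\end{proof}

\begin{proof}[Proof of Theorem C]
We return to the coordinates of $\T^2$. The state at time $0$ is $\mathcal E$, so $K_n$ maps $\frac1{128}Q_{n+1}$ onto $\frac1{128}Q_n$. Therefore
$$H_n^{-1}\big(\tfrac1{128}Q_{n_0}\big)=\tfrac1{128}Q_{n+1},\qquad\text{and so}\qquad \pi\big(\tfrac1{128}Q_{n_0}\big)=\{0\}.$$
The $j$-th iterate of this square is sent by $\pi$ to $j\alpha$, so its iterates are pairwise disjoint.

Now let $z\in\T^2$. The fibre $\pi^{-1}(z)$ is non-empty, because $\pi$ has degree one. By \eqref{eq:pi} it lies in $H_n(D_n)$, where $D_n$ is the ball of radius $3\ell_{n+1}$ around $z$. Lemma~\ref{lem:der} gives $\Lip K_j\leq\delta_j^{-1}\ell_j/\ell_{j+1}$ for all $j$. So $\Lip H_{n-1}\lesssim1/\ell_n$ by \eqref{eq:neg}.

Suppose that $z$ is at distance at least $\ell_{n+1}/\delta_n$ from all the points $j\alpha$ with $a_n\leq j\leq b_n$. Then Lemma~\ref{lem:der} gives $\|DK_n\|\lesssim\delta_n\ell_n/\ell_{n+1}$ on $D_n$. Hence $\operatorname{diam}H_n(D_n)\lesssim\delta_n$. If this happens for infinitely many $n$, the fibre is a single point.

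Otherwise, for all large $n$ there is $q_n\in[a_n,b_n]$ with $|z-q_n\alpha|<\ell_{n+1}/\delta_n$. Then
$$|(q_{n+1}-q_n)\alpha|<2\ell_{n+1}/\delta_n<\sqrt{\ell_{n+1}},$$
and \eqref{eq:sep} forces $q_{n+1}=q_n$. So $q_n$ is eventually constant, and $z\in\Z\alpha$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} E. Anders\'en and L. Lempert, \emph{On the group of holomorphic automorphisms of $\mathbb C^n$}, Invent. Math. 110 (1992).
\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem{CF} D. Calegari and M. Freedman, \emph{Distortion in transformation groups}, Geom. Topol. 10 (2006).
\bibitem{FK} B. Fayad and R. Krikorian, \emph{Herman's last geometric theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{FS} B. Fayad and M. Saprykina, \emph{Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
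\bibitem{GU1} S. Ghazouani and C. Ulcigrai, \emph{A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two}, Publ. Math. IH\'ES 138 (2023).
\bibitem{GU2} S. Ghazouani and C. Ulcigrai, \emph{Regularity of conjugacies of linearizable generalized interval exchange transformations}, arXiv:2304.06628.
\bibitem{GGY} N. Goncharuk, I. Gorbovickis and M. Yampolsky, \emph{Renormalization and rigidity of analytic non-linear interval exchange transformations}, arXiv:2609.14851.
\bibitem{Ha} G. R. Hall, \emph{A $C^\infty$ Denjoy counterexample}, Ergodic Theory Dynam. Systems 1 (1981).
\bibitem{He1} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).
\bibitem{He2} M. Herman, \emph{Some open problems in dynamical systems}, Proc. ICM (Berlin, 1998), Vol. II.
\bibitem{Ka} N. Karaliolios, \emph{Local rigidity of Diophantine translations in higher-dimensional tori}, Regul. Chaotic Dyn. 23 (2018).
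\bibitem{Kh} K. Khanin, \emph{Renormalization and rigidity}, Proc. ICM (Rio de Janeiro, 2018).
\bibitem{MMY2} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{Affine interval exchange maps with a wandering interval}, Proc. London Math. Soc. 100 (2010).
\bibitem{MMY3} S. Marmi, P. Moussa and J.-C. Yoccoz, \emph{Linearization of generalized interval exchange maps}, Ann. of Math. 176 (2012).
\bibitem{McS} P. McSwiggen, \emph{Diffeomorphisms of the torus with wandering domains}, Proc. Amer. Math. Soc. 117 (1993).
\bibitem{NS} A. Norton and D. Sullivan, \emph{Wandering domains and invariant conformal structures for mappings of the 2-torus}, Ann. Acad. Sci. Fenn. Math. 21 (1996).
\bibitem{Sch} S. Schreiber, \emph{On growth rates of subadditive functions for semiflows}, J. Differential Equations 148 (1998).
\bibitem{WZ} J. Wang and Z. Zhang, \emph{The rigidity of pseudo-rotations on the two-torus and a question of Norton--Sullivan}, Geom. Funct. Anal. 28 (2018).
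\bibitem{WY} Y. Wang and J. You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. 162 (2013).
\bibitem{Yo} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ec. Norm. Sup\'er. 17 (1984).
\bibitem{You} L.-S. Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems 17 (1997).
\end{thebibliography}

\end{document}
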